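\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\ph}{\varphi}
\newcommand{\nbar}[1]{\overline{#1}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
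\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\relint}{RelInt}

\begin{document}
\title[Unavoidable singularities in semistable reduction]{Unavoidable singularities in semistable reduction over rank one valuation rings and cycles of polysimplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which polystable singularities are needed in de Jong's alteration theorem over a rank one valuation ring with algebraically closed fraction field. If the value group has rational rank $r$, then products of at most $r$ semistable singularities suffice, and each such product occurs in every proper polystable model of every alteration of a suitable smooth projective variety. In particular, semistable alterations exist for all varieties if and only if $r=1$. We deduce that no local model can be dropped from the Abramovich--Karu notion of a semistable family, even if the total space may be altered. The proof attaches to an alteration a cycle made of products of simplices, and constructs a cochain which detects the cells of one prescribed type.
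\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Fix an algebraically closed field $K$ with a nontrivial real valuation $v$. Write $K^\circ$ for the valuation ring, $\Gamma\subset\R$ for the value group, and $r=\dim_\Q\Gamma$ for its rational rank, which may be infinite. A \emph{variety over $K^\circ$} is an integral, separated, flat $K^\circ$-scheme of finite type, and an \emph{alteration} is a proper, dominant, generically finite morphism. Over a complete discrete valuation ring, de Jong proved that every variety has a semistable alteration after a finite extension of the base \cite[Theorem 6.5]{deJong}. Two substitutes for this theorem are known over $K^\circ$. Temkin proved that a variety with smooth generic fiber has a semistable covering, which need not be proper over it \cite[Section 2]{TemkinAltered}. Adiprasito, Liu, Pak and Temkin proved that every variety has an alteration which is \emph{polystable} \cite{ALPT}. This means that, \'etale locally and up to a smooth factor, it is given by equations
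\begin{equation}\label{eqn:model}
u_{j0}u_{j1}\cdots u_{jm_j}=\varpi_j\qquad(j=1,\ldots,l)
\end{equation}
with $m_j\geq1$ and $0<v(\varpi_j)<\infty$. At a point where all the $u_{ja}$ vanish we call $l$ the \emph{number of factors} and the partition $(m_1,\ldots,m_l)$ the \emph{type}. A polystable variety is \emph{semistable} if all of its points have at most one factor.

This leaves the question of whether de Jong's theorem itself holds over $K^\circ$ and, if it does not, which of the singularities (\ref{eqn:model}) are really needed. Our main result answers this in all dimensions and all characteristics.

\begin{theorem}\label{thm:Main}
\
\begin{enumerate}
\item\label{part:Sufficient} Every variety over $K^\circ$ has a polystable alteration whose points have at most $r$ factors.
\item\label{part:Necessary} Let $\lambda=(n_1,\ldots,n_k)$ be a partition with $1\leq k\leq r$, and let $d\geq n_1+\cdots+n_k$. There is a smooth projective $K$-variety $X$ of dimension $d$ with the following property. If $\calY$ is a proper polystable variety over $K^\circ$ of relative dimension $d$ whose generic fiber has a dominant rational map to $X$, then $\calY$ has a point of type $\lambda$. If $\calY$ is projective, the same holds with no restriction on its dimension.
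\end{enumerate}
\end{theorem}

\noindent So in relative dimension $d$ there is a unique smallest list of types which suffices for alterations. It consists of all partitions of size at most $d$ with at most $r$ parts. The main assertion is part (\ref{part:Necessary}); part (\ref{part:Sufficient}) is a short deduction from \cite{ALPT} and \cite{ALT}. The case $\lambda=(1,1)$ gives the following.

\begin{cor}\label{cor:deJong}
Every variety over $K^\circ$ has a semistable alteration if and only if $r=1$. If $r\geq2$, there is a product of two smooth projective curves which is not dominated by the generic fiber of any projective semistable variety over $K^\circ$.
\end{cor}

There is a parallel question for families. Following Abramovich and Karu \cite{AK}, a morphism $X'\to B'$ of smooth varieties is \emph{semistable} if \'etale locally it has the form $b_j=u_{j0}\cdots u_{jm_j}$, where the $b_j$ are coordinates on $B'$ and the $u_{ja}$ are distinct members of a system of coordinates on $X'$. In characteristic zero, Adiprasito, Liu and Temkin proved that every family becomes semistable after an alteration of the base and a modification of the total space \cite{ALT}. We show that all of these local forms are needed, even when one may alter the total space.

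\begin{theorem}\label{thm:Families}
Let $\kappa$ be an algebraically closed field and let $\lambda=(n_1,\ldots,n_k)$ be a partition of $n\geq1$. There is a projective dominant morphism of varieties $X\to\A^k_\kappa$, with smooth geometrically connected generic fiber of dimension $n$, which has the following property. Let $B'\to\A^k_\kappa$ be an alteration, let $X'$ be an alteration of the main component of $X\times_{\A^k_\kappa}B'$, and suppose that $X'\to B'$ is semistable. Then some closed fiber of $X'\to B'$ has a point at which it is \'etale locally isomorphic to $\prod_{i=1}^k\{u_{i0}\cdots u_{in_i}=0\}$ at the origin.
\end{theorem}

Polystable reduction is often described as best possible; see \cite{AK}, \cite{ALPT} and \cite[Section 1]{Engel}. This description rests on Karu's example $xy=s$, $zw=t$ \cite[Section 0.4]{AK} and on its analogue over $K^\circ$, a product of two annuli of incommensurable moduli with no semistable formal model (\cite[Remark 3.4.2]{TemkinStable}, \cite[Remark 1.1.1]{TemkinAltered}). The underlying fact is that a polytope has a triangulation with rational slopes only if it is a dilate of a rational polytope \cite[Proposition 4.1.6]{ALPT}. Friedenberg used the same obstruction to find semistable toric varieties over $K^\circ$ with no semistable equivariant completion \cite[Section 5.4]{Friedenberg}. These results keep the function field or the analytic space fixed, and they only distinguish one factor from several. We know of no earlier result which rules out semistable alterations, or which shows, even for modifications, that two factors do not always suffice.

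Theorems \ref{thm:Main}(\ref{part:Necessary}) and \ref{thm:Families} come from a local statement. Call a point as in (\ref{eqn:model}) \emph{independent} if $v(\varpi_1),\ldots,v(\varpi_l)$ are linearly independent over $\Q$.

\begin{theorem}\label{thm:Persistence}
Let $f\colon\calY\to\calX$ be a morphism of varieties over $K^\circ$ which is either an alteration or projective and dominant. Suppose that $\calY$ is polystable and that $\calX$ is polystable near an independent point of type $\lambda\neq\emptyset$. Then $\calY$ has an independent point of type $\lambda$.
\end{theorem}

We reduce this to polyhedral geometry. The equations (\ref{eqn:model}) correspond to a \emph{polysimplex}, a product of rational simplices of dimensions $m_j$ dilated by the real numbers $v(\varpi_j)$. A morphism $f$ as above produces a \emph{relative cycle} on the polysimplex $\Delta$ of the given point of $\calX$. This is a linear combination of polysimplices in $\Delta$, possibly overlapping, whose facets cancel away from $\partial\Delta$.

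\begin{theorem}\label{thm:Cycles}
Let $\Delta$ be an independent polysimplex of positive dimension. Every relative cycle on $\Delta$ of nonzero degree involves an independent polysimplex of the same type as $\Delta$. In particular, every polyhedral subdivision of $\Delta$ into polysimplices has such a cell.
\end{theorem}

\noindent Section \ref{sec:preliminaries} has the precise definitions.

The proof of Theorem \ref{thm:Cycles} combines two constructions. The first is an alternating invariant of parallelotopes. It uses $\Q$-linear functionals on $\R$ in the manner of Dehn \cite{Dehn}, and in the plane it is essentially a component of the $J$-invariant of Kenyon and Smillie \cite{KenyonSmillie}. The second applies flag invariants of the kind introduced by Hadwiger \cite{Hadwiger} to each factor of a cell separately. In Lemma \ref{lemma:Box} and Proposition \ref{prop:Subdivision} we trade $\Q$-linearly independent real numbers for extra coordinates, which is the combinatorial noetherian reduction of \cite[Theorem 1.3]{Friedenberg}. The cycle attached to $f$ is a polystable relative of the skeletal multiplicity formula of Gubler, Rabinoff and Werner \cite[Theorem 8.4]{GRW}. We need the cancellation of individual facets, and we prove it directly.

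The paper is organized as follows. Example \ref{example:Rectangle}, which closes this introduction, describes the case $\lambda=(1,1)$. Section \ref{sec:preliminaries} introduces polysimplices and their chains, and Section \ref{sec:Cells} proves Theorem \ref{thm:Cycles}. Section \ref{sec:Subdivisions} constructs the subdivisions used for Theorem \ref{thm:Main}(\ref{part:Sufficient}). In Section \ref{sec:Alterations} we turn to schemes and prove Theorems \ref{thm:Persistence}, \ref{thm:Main} and \ref{thm:Families}.

\begin{example}\label{example:Rectangle}
Let $\alpha_1,\alpha_2\in\Gamma$ be positive and linearly independent over $\Q$. For $i=1,2$, let $C_i$ be a smooth curve in an abelian surface with good reduction, and suppose that its closure has a node $t_0t_1=\pi_i$ with $v(\pi_i)=\alpha_i$. The surface in Corollary \ref{cor:deJong} is $C_1\times C_2$. The product of the two nodes corresponds to the rectangle $\Delta=[0,\alpha_1]\times[0,\alpha_2]$, and a semistable alteration would give a relative cycle on $\Delta$ of positive degree consisting of triangles.

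Choose $\Q$-linear maps $\ph_1,\ph_2\colon\R\to\Q$ with $\ph_a(\alpha_b)=\delta_{ab}$. Set $c(P)=0$ if $P$ is a triangle. If $P$ is a parallelogram with positively oriented edge vectors $\beta_1e_1$ and $\beta_2e_2$, where $e_1,e_2\in\Q^2$, set
$$c(P)=\big(\ph_1(\beta_1)\ph_2(\beta_2)-\ph_2(\beta_1)\ph_1(\beta_2)\big)\big(x_1(e_1)x_2(e_2)+x_2(e_1)x_1(e_2)\big).$$
Lemma \ref{lemma:Box} shows that the value of $c$ on a relative cycle is its degree. So a parallelogram must occur.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.2]
\fill[gray!20] (0,0) rectangle (1.7,1.1);
\draw (0,0)--(2.8,0)--(0,2.8)--cycle;
\draw (1.7,0)--(1.7,1.1)--(0,1.1);
\node at (.85,.55) {$\Delta$};
\node[below] at (.85,0) {$\alpha_1$};
\node[below] at (2.25,0) {$\alpha_2$};
\node[left] at (0,.55) {$\alpha_2$};
\node[left] at (0,1.95) {$\alpha_1$};
\end{tikzpicture}
\caption{The rectangle $\Delta$ as a signed sum of three triangles.}
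\label{figure:Triangles}
\end{figure}

The cancellation of whole facets is essential here. The rectangle can be covered by overlapping triangles with rational slopes, which is why Temkin's semistable coverings exist. It is also a signed sum of three such triangles, as in Figure \ref{figure:Triangles}, so $c$ is not a scissors congruence invariant.
\end{example}

\section{Preliminaries}\label{sec:preliminaries}

This section collects the polyhedral notions that we need. A simplex in $\R^n$ is \emph{rational} if its vertices lie in $\Q^n$.

\begin{defi}
A \emph{polysimplex} in $\R^n$ is a Minkowski sum
$$P=p+\beta_1S_1+\cdots+\beta_lS_l,$$
where $p\in\R^n$, each $\beta_j$ is a positive real number, each $S_j$ is a rational simplex of dimension $m_j\geq1$, and $\dim P=m_1+\cdots+m_l$. The $\beta_jS_j$ are the \emph{factors} of $P$, the $\beta_j$ are its \emph{scales}, and the partition $(m_1,\ldots,m_l)$ is its \emph{type}. We call $P$ \emph{independent} if its scales are linearly independent over $\Q$.
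\end{defi}

Two edges at a vertex of $P$ come from the same factor exactly when they span a triangular face. So the factors are unique up to order and translation, and the scales are unique up to positive rational multiples. Faces of polysimplices are polysimplices, and faces of independent ones are independent.

An \emph{$m$-chain} is a formal $\Q$-linear combination of oriented $m$-dimensional polysimplices, where reversing an orientation changes the sign. We impose no other relations. In particular, a polysimplex is not identified with its subdivisions. A chain \emph{involves} those polysimplices whose coefficient is nonzero. The boundary $\partial P$ is the sum of the facets of $P$ with their induced orientations. If the $S_j$ are oriented and $P$ has the product orientation, then
\begin{equation}\label{eqn:Leibniz}
\partial P=\sum_{j=1}^l(-1)^{m_1+\cdots+m_{j-1}}\big(p+\beta_1S_1+\cdots+\beta_j\partial S_j+\cdots+\beta_lS_l\big),
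\end{equation}
where the $j$th term is expanded linearly in $\partial S_j$.

\begin{defi}
Let $D$ be an oriented polytope of dimension $m\geq1$. A \emph{relative cycle} on $D$ is an $m$-chain $z$ involving only polysimplices contained in $D$, such that $\partial z$ involves only polysimplices contained in the relative boundary of $D$.
\end{defi}

A polysimplex involved in $\partial z$ is convex of dimension $m-1$, so it lies in exactly one facet of $D$. Thus $\partial z=\sum_Fz_F$, where $F$ runs over the facets and $z_F$ is the part of $\partial z$ contained in $F$.

\begin{lemma}\label{lemma:Degree}
Let $z=\sum a_PP$ be a relative cycle on $D$, with each $P$ oriented like $D$. Then the function $\sum a_P\mathbf{1}_P$ takes a constant value $\deg z$ almost everywhere on $D$. If $m\geq2$, then each $z_F$ is a relative cycle on $F$ of degree $\pm\deg z$.
\end{lemma}
\begin{proof}
Work in the affine span of $D$. When we cross a hyperplane at a general point, $\sum a_P\mathbf{1}_P$ jumps, up to sign, by the multiplicity at that point of the part of $\partial z$ lying in the hyperplane. So there are no jumps in the interior of $D$, and $z_F$ has multiplicity $\pm\deg z$ at a general point of $F$. Finally $\partial z_F=-\sum_{F'\neq F}\partial z_{F'}$, so $\partial z_F$ involves only polysimplices lying in the boundary of $F$.
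\end{proof}

For schemes we also need integral structures. A \emph{standard polysimplex} is a polytope
\begin{equation}\label{eqn:Standard}
P=\Big\{(w_{ja})_{1\leq j\leq l,\ 0\leq a\leq m_j}\ \Big|\ w_{ja}\geq0,\ \sum_aw_{ja}=\beta_j\Big\}
\end{equation}
with $m_j\geq1$ and $\beta_j\in\Gamma_{>0}$. Its \emph{tangent lattice} consists of the integer vectors parallel to it. Let $\Aff(P)$ be the group of functions $\gamma+\sum e_{ja}w_{ja}$ on $P$ with $\gamma\in\Gamma$ and $e_{ja}\in\Z$. We equip a subpolytope of $P$ with the restrictions of these functions, and an \emph{isomorphism} is an affine bijection which identifies the groups of functions.

The $w_{ja}$ are the primitive nonnegative equations of the facets of $P$. The blocks $\{w_{j0},\ldots,w_{jm_j}\}$ correspond to the minimal sets of facets with empty intersection. Hence an isomorphism of standard polysimplices is a permutation of coordinates which respects the blocks and the numbers $\beta_j$. In particular, $\Aut(P)$ is finite.

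\section{Existence of cells of a prescribed type}\label{sec:Cells}

In this section we prove Theorem \ref{thm:Cycles}. Let $\lambda=(n_1,\ldots,n_k)$ be the type of $\Delta$ and let $n=\dim\Delta$. After a translation and a rational linear change of coordinates, we may assume that
$$\Delta=\Big\{(x_{ia})_{1\leq i\leq k,\ 1\leq a\leq n_i}\ \Big|\ x_{ia}\geq0,\ \sum_ax_{ia}\leq\alpha_i\Big\}\subset\R^{n_1}\times\cdots\times\R^{n_k}=\R^n,$$
with $\alpha_1,\ldots,\alpha_k$ linearly independent over $\Q$. Fix $\Q$-linear maps $\ph_1,\ldots,\ph_k\colon\R\to\Q$ with $\ph_a(\alpha_b)=\delta_{ab}$. The theorem follows at once from the next statement.

\begin{prop}\label{prop:Cochain}
There is a linear functional $c$ on $n$-chains which vanishes on all polysimplices except the independent ones of type $\lambda$, and which satisfies $c(z)=\pm\deg z$ for every relative cycle $z$ on $\Delta$.
\end{prop}

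The proof has three steps. We first construct a chain map which splits a cell with $k$ factors into its factors. We then evaluate flag invariants on these factors, and obtain a functional $c_{\mathbf d}$ for each of a family of faces $\Delta_{\mathbf d}$ of $\Delta$. Finally we compute $c_{\mathbf d}$ on the smallest of these faces, which is a box, and climb from there to $\Delta$ one dimension at a time.

For $m\geq1$, let $E_m$ be the $\Q$-vector space generated by symbols $[S]$, where $S\subset\R^n$ is an oriented rational $m$-simplex, subject to three relations. Reversing the orientation changes the sign, rational translates have the same symbol, and $[qS]=q[S]$ for $q\in\Q_{>0}$. The usual boundary for $m\geq2$, together with $\partial=0$ on $E_1$, makes $E=\bigoplus_{m\geq1}E_m$ a complex. We give $E^{\otimes k}$ the usual differential.

Let $P$ be an oriented polysimplex with exactly $k$ factors. Choose an ordering $\beta_1S_1,\ldots,\beta_kS_k$ of the factors, and orient the $S_j$ so that $P$ has the product orientation. The element
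$$\det\big(\ph_a(\beta_j)\big)_{a,j}\;[S_1]\otimes\cdots\otimes[S_k]$$
depends only on the ordering. Indeed, it does not change if we reverse two of the orientations or replace $(\beta_j,S_j)$ with $(q^{-1}\beta_j,qS_j)$. Let $\Theta(P)\in E^{\otimes k}$ be the sum of these elements over all $k!$ orderings. If $P$ does not have exactly $k$ factors, let $\Theta(P)=0$.

\begin{lemma}\label{lemma:ChainMap}
We have $\Theta\circ\partial=\partial\circ\Theta$.
\end{lemma}
\begin{proof}
Consider (\ref{eqn:Leibniz}). A term with $m_j=1$ is the difference of two translates of one oriented polysimplex, so $\Theta$ vanishes on it. A term with $m_j\geq2$ involves polysimplices with the same number of factors and the same scales as $P$. So both sides vanish on $P$ if $l\neq k$. If $l=k$ then, for each ordering of the factors, the terms with $m_j\geq2$ are those of the differential of $E^{\otimes k}$.
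\end{proof}

For $1\leq i\leq k$ and $1\leq m\leq n_i$, let $V_i^m\subset\R^{n_i}$ be the span of the first $m$ coordinate vectors. For a simplex $S$, let $W_i(S)$ be the linear space parallel to the projection of $S$ to $\R^{n_i}$. We define linear maps $h_i^m\colon E_m\to\Q$ recursively. If $W_i(S)\not\subset V_i^m$, set $h_i^m(S)=0$. Otherwise set
$$h_i^1([s_0,s_1])=x_{i1}(s_1-s_0),\qquad h_i^m(S)=h_i^{m-1}(\partial S)\quad\text{for }m\geq2.$$

\begin{lemma}\label{lemma:Flags}
\
\begin{enumerate}
\item\label{part:Closed} If $\dim S=m+1$ and $W_i(S)\subset V_i^m$, then $h_i^m(\partial S)=0$.
\item\label{part:Support} If $\dim S=m$ and $h_i^m(S)\neq0$, then $W_i(S)=V_i^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(\ref{part:Closed}) For $m=1$, the increments of $x_{i1}$ around a triangle sum to zero. For $m\geq2$, we have $h_i^m(\partial S)=h_i^{m-1}(\partial\partial S)=0$.

(\ref{part:Support}) This is clear for $m=1$. For $m\geq2$, some facet $S'$ of $S$ has $h_i^{m-1}(S')\neq0$, so by induction $V_i^{m-1}\subset W_i(S)\subset V_i^m$. By part (\ref{part:Closed}) the first inclusion is strict.
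\end{proof}

Let $\mathbf d=(d_1,\ldots,d_k)$ with $1\leq d_i\leq n_i$, and let $\Delta_{\mathbf d}$ be the face $\Delta\cap\prod_iV_i^{d_i}$. Let $h_{\mathbf d}$ be the functional on $E^{\otimes k}$ given by
$$[S_1]\otimes\cdots\otimes[S_k]\mapsto h_1^{d_1}(S_1)\cdots h_k^{d_k}(S_k)$$
in multidegree $\mathbf d$, and by zero in all other multidegrees. Put $c_{\mathbf d}=h_{\mathbf d}\circ\Theta$. We first treat $\mathbf 1=(1,\ldots,1)$.

\begin{lemma}\label{lemma:Box}
If $z$ is a relative cycle on $\Delta_{\mathbf 1}$, then $c_{\mathbf 1}(z)=\deg z$.
\end{lemma}
\begin{proof}
Write $x_i=x_{i1}$, so that $\Delta_{\mathbf 1}=\prod_i[0,\alpha_i]\subset\R^k$, with the standard orientation. On a polysimplex $P=p+\sum\beta_jS_j$ in $\R^k$, define affine functions $g_{ia}$ for $1\leq i,a\leq k$ by
$$g_{ia}\Big(p+\sum_j\beta_js_j\Big)=\ph_a(x_i(p))+\sum_j\ph_a(\beta_j)x_i(s_j)\qquad(s_j\in S_j).$$
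Together they map $P$ to a rational polytope in $\R^{k^2}$. The function $g_{ia}$ agrees with $\ph_a\circ x_i$ at the vertices. Hence it depends only on $P$, and it restricts to the corresponding function on each face. So we can integrate forms in the $g_{ia}$ and $x_i$ over chains cell by cell, and Stokes' formula holds. Put
$$\omega=\sum_{\rho\in\mathfrak S_k}\sgn(\rho)\,dg_{1\rho(1)}\wedge\cdots\wedge dg_{k\rho(k)}.$$

We claim that $\int_P\omega=c_{\mathbf 1}(P)$ for every $k$-dimensional $P$. Let $b_1e_1,\ldots,b_ke_k$ be the edge vectors at a vertex of $P$, where $e_j\in\Q^k$ and $b_j$ is the scale of the factor containing that edge. We may orient $P$ by $e_1,\ldots,e_k$. If $P$ has type $(m_1,\ldots,m_l)$, then
\begin{align*}
m_1!\cdots m_l!\int_P\omega&=\sum_{\rho,\sigma\in\mathfrak S_k}\sgn(\rho)\sgn(\sigma)\prod_i\ph_{\rho(i)}(b_{\sigma(i)})\,x_i(e_{\sigma(i)})\\
&=\det\big(\ph_a(b_j)\big)\sum_{\sigma\in\mathfrak S_k}\prod_ix_i(e_{\sigma(i)}).
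\end{align*}
If $l<k$, then two of the $b_j$ are equal and this is zero, as is $c_{\mathbf 1}(P)$. If $l=k$, then this is $c_{\mathbf 1}(P)$, because reordering the factors changes the determinant and the product orientation by the same sign. This proves the claim.

It remains to compute $\int_z\omega$. Fix $\rho$, and put $g_i=g_{i\rho(i)}$ and $\bar g_i=\ph_{\rho(i)}(\alpha_i)x_i/\alpha_i$. On a polysimplex contained in one of the facets $x_i=0$ or $x_i=\alpha_i$, the functions $g_i$ and $\bar g_i$ are constant and equal. In $\int_zdg_1\wedge\cdots\wedge dg_k$, replace $g_i$ with $\bar g_i$ for $i=1,\ldots,k$ in turn. By Stokes' formula, the $i$th replacement changes the integral by
$$\pm\int_{\partial z}(g_i-\bar g_i)\,d\bar g_1\wedge\cdots\wedge d\bar g_{i-1}\wedge dg_{i+1}\wedge\cdots\wedge dg_k.$$
On the facets where $x_i$ is constant we have $g_i=\bar g_i$. On the facets where $x_j$ is constant, with $j\neq i$, we have $dg_j=d\bar g_j=0$. So the change is zero, and
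$$\int_zdg_1\wedge\cdots\wedge dg_k=\int_zd\bar g_1\wedge\cdots\wedge d\bar g_k=\deg z\cdot\prod_i\ph_{\rho(i)}(\alpha_i).$$
The product is $1$ if $\rho$ is the identity and $0$ otherwise. Hence $\int_z\omega=\deg z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Cochain}]
Take $c=c_{(n_1,\ldots,n_k)}$. If $c(P)\neq0$, then $P$ has $k$ factors, their dimensions are $n_1,\ldots,n_k$ in some order, and $\det(\ph_a(\beta_j))\neq0$. So $P$ is independent of type $\lambda$.

We show by induction on $d_1+\cdots+d_k$ that $c_{\mathbf d}(z)=\pm\deg z$ for every relative cycle $z$ on $\Delta_{\mathbf d}$. The case $\mathbf d=\mathbf 1$ is Lemma \ref{lemma:Box}. Otherwise choose $i$ with $d_i\geq2$, and let $\mathbf d'$ be obtained from $\mathbf d$ by lowering $d_i$ by one. We evaluate $c_{\mathbf d'}(\partial z)$ in two ways.

By Lemma \ref{lemma:ChainMap}, $c_{\mathbf d'}(\partial z)=h_{\mathbf d'}(\partial\Theta(z))$. Since $z$ lies in $\Delta_{\mathbf d}$, every simplex $S$ appearing in the definition of $\Theta(z)$ satisfies $W_j(S)\subset V_j^{d_j}$ for all $j$. For $j\neq i$, the terms in which $\partial$ acts on the $j$th tensor factor therefore vanish by Lemma \ref{lemma:Flags}(\ref{part:Closed}). In the remaining terms we have $h_i^{d_i-1}(\partial S_i)=h_i^{d_i}(S_i)$. Thus
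$$c_{\mathbf d'}(\partial z)=(-1)^{d_1+\cdots+d_{i-1}}c_{\mathbf d}(z).$$

On the other hand, $\partial z=\sum_Fz_F$. Suppose that $c_{\mathbf d'}(z_F)\neq0$. By Lemma \ref{lemma:Flags}(\ref{part:Support}), for every $j$ the linear space parallel to the projection of $F$ to $\R^{n_j}$ contains $V_j^{d'_j}$. A facet $F$ is obtained from $\Delta_{\mathbf d}$ by replacing one simplex factor with one of its facets. This must be the $i$th factor, and the new facet must be parallel to $V_i^{d_i-1}$. As $d_i\geq2$ there is only one such facet, so $F=\Delta_{\mathbf d'}$. By induction and Lemma \ref{lemma:Degree},
$$c_{\mathbf d'}(\partial z)=c_{\mathbf d'}(z_{\Delta_{\mathbf d'}})=\pm\deg z.$$
Comparing the two formulas completes the induction.
\end{proof}

\section{Subdivisions with independent scales}\label{sec:Subdivisions}

We now show that every standard polysimplex can be cut into independent ones. This section is needed only for part (\ref{part:Sufficient}) of Theorem \ref{thm:Main}. We use the following special case of \cite[Theorem 2.7]{ALT}.

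\begin{theorem}[Adiprasito--Liu--Temkin]\label{thm:ALT}
Let $p\colon L\to L_0$ be a map of lattices which sends a full-dimensional pointed rational cone $\sigma$ into a full-dimensional pointed rational cone $\tau$. There is a rational subdivision of $\tau$ in which each maximal cone $\tau'$ is generated by a basis of a finite index sublattice $L_{\tau'}\subset L_0$, and for each $\tau'$ there is a projective subdivision of $\sigma\cap p^{-1}(\tau')$, with the following properties. With respect to $p^{-1}(L_{\tau'})$ and $L_{\tau'}$, every cone of the latter subdivision is unimodular and maps onto a face of $\tau'$, surjectively on lattices. These subdivisions are invariant under the automorphisms of $(\sigma,L)$ which commute with $p$.
\end{theorem}

\noindent Here a subdivision is \emph{projective} if its maximal cones are the domains of linearity of a concave function. The invariance is a case of the quasi-locality in \cite{ALT}.

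\begin{prop}\label{prop:Subdivision}
Let $P$ be a standard polysimplex. There is an $\Aut(P)$-invariant function $\psi\geq0$ on $P$ which is the minimum of finitely many elements of $\Aff(P)$ and whose domains of linearity are isomorphic to independent standard polysimplices.
\end{prop}
\begin{proof}
Write $P$ as in (\ref{eqn:Standard}); we may assume that $l\geq1$. Choose a basis $\gamma=(\gamma_1,\ldots,\gamma_s)$ of the group generated by the $\beta_j$, with all $\gamma_i>0$, and write $\beta_j=b_j\cdot\gamma$ with $b_j\in\Z^s$. Consider the pointed rational cone
$$\sigma=\Big\{(w,\xi)\ \Big|\ w_{ja}\geq0,\ \xi\in\R_{\geq0}^s,\ \sum_aw_{ja}=b_j\cdot\xi\Big\},$$
the lattice $L$ of integer points in its span, and the projection $p\colon\sigma\to\tau=\R^s_{\geq0}$. The fiber over $\gamma$ is $P$, the fiber over $0$ is a point, and $\Aut(P)$ acts on $\sigma$ over $\tau$ by permuting the $w_{ja}$.

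Apply Theorem \ref{thm:ALT}. The point $\gamma$ lies on no rational hyperplane, so it is in the interior of a maximal cone $\tau'$. Let $\epsilon_1,\ldots,\epsilon_s$ be the basis of $L_{\tau'}$ generating $\tau'$. Then $\gamma=\sum\gamma_i'\epsilon_i$, where the $\gamma_i'$ are positive and linearly independent over $\Q$. They lie in $\Gamma$ because $\Gamma$ is divisible.

Let $\sigma'$ be a maximal cone over $\tau'$. It is generated by a basis of $p^{-1}(L_{\tau'})$, and each basis vector maps to one of the $\epsilon_i$. Label the basis $\epsilon_{ia}$ accordingly, and let $w'_{ia}$ be the dual basis. The restrictions of the $w'_{ia}$ to $P$ generate $\Aff(P)$ together with $\Gamma$, and
$$\sigma'\cap p^{-1}(\gamma)=\Big\{w'_{ia}\geq0,\ \sum_aw'_{ia}=\gamma_i'\Big\}.$$
After we discard the blocks with one element, this is an independent standard polysimplex.

Choose a concave function which defines the subdivision of $\sigma\cap p^{-1}(\tau')$. Such functions form a relatively open rational cone, so we may assume that its linear pieces are integral on $L$. Sum its translates under $\Aut(P)$, restrict to $P$, and add a large constant in $\Gamma$. The result is the desired $\psi$.
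\end{proof}

\section{Alterations of polystable schemes}\label{sec:Alterations}

We now apply these results to schemes. Section \ref{subsec:Background} sets up the local theory, and Section \ref{subsec:Persistence} deduces Theorem \ref{thm:Persistence} from Theorem \ref{thm:Cycles}. Sections \ref{subsec:Sufficient} and \ref{subsec:Necessary} prove the two parts of Theorem \ref{thm:Main}, and Section \ref{subsec:Families} treats families.

\subsection{Background on polystable schemes}\label{subsec:Background}

Let $\kappa$ be the residue field of $K$, which is algebraically closed. The generic and special fibers of a $K^\circ$-scheme $\calY$ are $\calY_\eta$ and $\calY_s$. Unless stated otherwise, a \emph{point} of $\calY$ is a closed point of $\calY_s$. The \emph{tube} $\tube{y}$ of a point $y$ is the set of elements of $\calY(K^\circ)$ which specialize to $y$.

Let $P$ be as in (\ref{eqn:Standard}), choose $\varpi_j\in K$ with $v(\varpi_j)=\beta_j$, and let $R_P$ be the quotient of $K^\circ[u_{ja}]$ by the equations (\ref{eqn:model}). A \emph{monomial} is an expression $\mu=c\prod u_{ja}^{e_{ja}}$ with $c\in K^\times$ and $e_{ja}\in\Z$. Up to a unit of $K^\circ$, it is determined by the function $\ell_\mu=v(c)+\sum e_{ja}w_{ja}\in\Aff(P)$. The ring $R_P$ is spanned by the monomials with $\ell_\mu\geq0$ on $P$, so it is normal \cite[Section 6]{Gubler}.

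A \emph{chart} on $\calY$ is an \'etale $\calY$-scheme $U$ of finite type with an \'etale morphism to some $\Spec R_P[q_1,\ldots,q_e]$. A $K^\circ$-scheme of finite type is \emph{polystable} if it is covered by charts. It is then flat and normal, with smooth generic fiber. A chart is \emph{centered} at $y$ if all $u_{ja}$ and $q_b$ vanish at a chosen point over $y$, which we also call $y$. Such a chart identifies $\tube y$ with the tube of the origin, and over the completion of $K$ this identification comes from an isomorphism of analytic spaces \cite[Lemma 4.4]{Berkovich}. In particular, the vectors $v(u(p))$ with $p\in\tube y$ are exactly the points of $\relint P$ with coordinates in $\Gamma$.

For a face $F$ of $P$, let $U_F\subset U_s$ be the locus where $u_{ja}$ is nonzero exactly when $w_{ja}$ vanishes on $F$. Its closure $\nbar{U_F}$ is cut out by the remaining $u_{ja}$, and is smooth of codimension $\dim F$ in $U_s$. Near a point of $U_F$, we can absorb the invertible coordinates of each block into one that vanishes, and use their translates as additional coordinates $q_b$. This gives a chart centered at that point whose polysimplex is $F$.

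\begin{lemma}\label{lemma:Extension}
Let $U$ be polystable, let $y$ be a point of $U$, let $\calW$ be a proper $K^\circ$-scheme, and let $g\colon U_\eta\to\calW_\eta$ be a morphism. Suppose that the specializations of the points $g(p)$, for $p\in\tube y$, lie in one affine open subset of $\calW_s$. Then $g$ extends over a neighborhood of $y$.
\end{lemma}
\begin{proof}
Let $\calG\subset U\times\calW$ be the schematic closure of the graph of $g$. It is flat and of finite type over $K^\circ$, so each closed point of $\calG_s$ lifts to a $K^\circ$-point \cite[Proposition 4.14]{Gubler}. The fiber of $\calG\to U$ over $y$ is therefore proper and contained in an affine scheme, so it is finite. Hence $\calG\to U$ is finite over a neighborhood of $y$. It is also birational and $U$ is normal, so it is an isomorphism there.
\end{proof}

The first part of the next lemma is familiar for semistable schemes; compare \cite[Section 2.3]{TemkinAltered}. We include a proof in the generality that we need.

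\begin{lemma}\label{lemma:Local}
Let $U$ be a chart centered at $y$.
\begin{enumerate}
\item\label{part:Monomial} Every invertible function $g$ on $U_\eta$ is, near $y$, a unit times a monomial.
\item\label{part:Abelian} If $\calA$ is an abelian scheme over $K^\circ$, then every morphism $g\colon U_\eta\to\calA_\eta$ extends over a neighborhood of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts we verify the hypothesis of Lemma \ref{lemma:Extension}, and for that we may work over the completion of $K$. The $u_{ja}$ with $a\geq1$ and the $q_b$ are analytic coordinates on the tube.

(\ref{part:Monomial}) Expand $g$ on the tube as a Laurent series in $u$ and a power series in $q$. Let $(w,\rho)\in\relint P\times\R^e_{>0}$ have coordinates in $\Gamma$. The affinoid domain $\{v(u)=w,\ v(q)\geq\rho\}$ has reduction $\G_m^{\dim P}\times\A^e$, whose units are scalar multiples of characters. So on this domain a single term of the series is strictly dominant, and that term does not involve $q$. The set of all $(w,\rho)$ at which two terms tie for dominance is locally a finite union of polyhedra with rational slopes and constants in $\Gamma$. It has no point with coordinates in $\Gamma$, so it is empty. By connectedness, one monomial $\mu$ dominates everywhere. We may replace its coefficient with an element of $K$ of the same valuation. Then $g/\mu$ has valuation zero on $\tube y$. By Lemma \ref{lemma:Extension} it extends to a morphism to $\pp^1$ near $y$. This morphism sends $y$ into $\G_m$, so $g/\mu$ is a unit.

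(\ref{part:Abelian}) By varying one coordinate at a time, we can join any two elements of $\tube y$ by a chain of closed discs and annuli in the tube. Let $D$ be one of them, viewed as a Berkovich space. For $\xi\in D$, the residue field of the valued field $\mathcal H(\xi)$ is $\kappa$ or $\kappa(t)$. Since $\calA_s$ contains no rational curve, the reduction of $g(\xi)$ is a closed point. Preimages of closed points under reduction are open and $D$ is connected, so the reduction is constant on $D$. Hence it is constant on $\tube y$.
\end{proof}

In part (\ref{part:Monomial}) we write $\ell_g=\ell_\mu$. This function is characterized by $v(g(p))=\ell_g(v(u(p)))$ for $p\in\tube y$. Given two charts centered at $y$, the coordinates $u_{ja}$ of each are units times monomials in those of the other, on a common \'etale neighborhood. So their polysimplices are canonically isomorphic, compatibly with the functions $\ell_g$. We write $P_y$ for this polysimplex. In particular, the type of $y$ and its independence do not depend on the chart.

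Suppose that $\calY$ is polystable of pure relative dimension $N$, and call $\dim P_y$ the \emph{depth} of $y$. In a chart, the locus of depth $m$ is the disjoint union of the $U_F$ with $\dim F=m$. So the points of depth $m$ are the closed points of a smooth locally closed subscheme of $\calY_s$ of pure dimension $N-m$. We call its connected components the \emph{strata} of depth $m$. There are finitely many strata, and the closure of a stratum adds only points of greater depth.

\subsection{Persistence of independent points}\label{subsec:Persistence}

Let $f\colon\calY\to\calX$ be as in Theorem \ref{thm:Persistence}, with $\lambda=(n_1,\ldots,n_k)$ a partition of $n$. Replace $\calX$ with a chart centered at the given point, and $\calY$ with its pullback. Then $f$ is proper and surjective, $\calX$ has relative dimension $n+e$ for some $e\geq0$, and $\calY$ is polystable of pure relative dimension $N$. Either $N=n+e$ or $f$ is projective.

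We write the equations of the chart as $t_{i0}\cdots t_{in_i}=\pi_i$ and put $\alpha_i=v(\pi_i)$. Using the coordinates with $a\geq1$, we identify its polysimplex with the polytope $\Delta\subset\R^n$ of Section \ref{sec:Cells}. Let $Z\subset\calX_s$ be the common zero locus of the $t_{ia}$. It is smooth of dimension $e$, and after shrinking $\calX$ we may assume that it is irreducible.

Let $W\subset f^{-1}(Z)$ be a closed subvariety of dimension $N-n$. Its fiber over the generic point of $Z$ is either empty or proper of dimension $N-n-e$ over $\kappa(Z)$. Let $\deg W$ be the degree of this fiber, taken with respect to a fixed $f$-ample line bundle if $N>n+e$. Thus $\deg W>0$ if $W$ dominates $Z$, and $\deg W=0$ otherwise. The linear extension of $\deg$ vanishes on the divisor of any nonzero rational function on an $(N-n+1)$-dimensional closed subvariety of $f^{-1}(Z)$.

The pullbacks of the $t_{ia}$ are regular on $\calY$ and invertible on $\calY_\eta$. For a point $y$ of $\calY$, the functions $\ell_{t_{ia}}$ with $a\geq1$ therefore define an affine map
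$$\tau_y\colon P_y\to\Delta$$
with integral linear part. Let $Q_y$ be its image. If $\tau_y$ is injective, we call $y$ \emph{nondegenerate}. In that case $Q_y$ is a polysimplex with the same type and scales as $P_y$, and we let $\iota_y$ be the index of the image of the tangent lattice of $P_y$ in its saturation in $\Z^n$.

Take a chart $U$ centered at $y$ on which every $t_{ia}$ is a unit times a monomial. For each point $y'$ of $U_F$ we have $\tau_{y'}=\tau_y|_F$. So $Q_y$, nondegeneracy and $\iota_y$ are constant along each stratum $S$, and we write $Q_S$ and $\iota_S$. If $Q_S\not\subset\partial\Delta$, then no $t_{ia}$ is a unit at a point of $S$, so $\nbar S\subset f^{-1}(Z)$. We can therefore define an $n$-chain
$$z=\sum_S\iota_S\deg(\nbar S)\,Q_S,$$
where $S$ runs over the nondegenerate strata of depth $n$ and each $Q_S$ has the orientation of $\R^n$.

\begin{lemma}\label{lemma:Balanced}
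The chain $z$ is a relative cycle on $\Delta$.
\end{lemma}
\begin{proof}
Let $G$ be a facet of one of the $Q_S$, with $G\not\subset\partial\Delta$. Write the affine span of $G$ as $\{\ell=0\}$, where $\ell=\sum c_{ia}x_{ia}-\gamma$, the vector $(c_{ia})\in\Z^n$ is primitive, and $\gamma\in\Gamma$. For a nondegenerate stratum $S$ of depth $n$, let $\varepsilon_S=\pm1$ be the sign of $\ell$ on the interior of $Q_S$ if $G$ is a facet of $Q_S$, and let $\varepsilon_S=0$ otherwise. Up to sign, the coefficient of $G$ in $\partial z$ is $\sum_S\varepsilon_S\iota_S\deg\nbar S$. We must show that this is zero.

Choose $\varpi\in K$ with $v(\varpi)=\gamma$, and put $g=\varpi^{-1}\prod t_{ia}^{c_{ia}}$. At every point $y$ we have $\ell_g=\ell\circ\tau_y$. Let $T$ run over the strata of depth $n-1$ with $Q_T=G$. These are nondegenerate, and $\nbar T\subset f^{-1}(Z)$. At the points of $T$ we have $\ell_g=0$, so $g$ is a unit there and restricts to a nonzero rational function on $\nbar T$. It suffices to prove the equality of cycles
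\begin{equation}\label{eqn:Divisor}
\sum_T\iota_T\divi\big(g|_{\nbar T}\big)=\sum_S\varepsilon_S\iota_S[\nbar S],
\end{equation}
since the left side has degree zero.

A prime divisor of $\nbar T$ which does not meet $T$ has dimension $N-n$ and consists of points of depth at least $n$. So it is the closure of a stratum of depth $n$. Fix any stratum $S$ of depth $n$, a point $y\in S$, and a small chart $U$ centered at $y$. The branches of $\bigcup\nbar T$ at $y$ are the $\nbar{U_F}$, where $F$ runs over the facets of $P_y$ with $\tau_y(F)=G$. Let $w_F$ be the coordinate which vanishes on such a facet, and let $u_F$ be the corresponding coordinate on $U$. Then $\ell\circ\tau_y=e_Fw_F$ for an integer $e_F$, so $g$ is a unit times $u_F^{e_F}$. On the smooth scheme $\nbar{U_F}$, the function $u_F$ is a reduced equation for the preimage of $S$. Orders of vanishing can be computed \'etale locally and are additive over branches. Hence the coefficient of $[\nbar S]$ on the left of (\ref{eqn:Divisor}) is $\sum_F\iota_Fe_F$, where $\iota_F$ is the index attached to $\tau_y|_F$.

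Suppose that $S$ is degenerate. If a facet $F$ as above exists, then $Q_S$ lies in the affine span of $G$, so $e_F=0$. Thus the coefficient is zero. Suppose that $S$ is nondegenerate. Then there is one such $F$ if $G$ is a facet of $Q_S$, and none otherwise. In the first case, the tangent lattice of $P_y$ is generated by that of $F$ and a vector on which the linear part of $w_F$ equals $1$. Since $\ell$ is primitive, this gives $\iota_S=\iota_F|e_F|$. The sign of $e_F$ is $\varepsilon_S$, which proves (\ref{eqn:Divisor}).
\end{proof}

\begin{lemma}\label{lemma:Positive}
We have $\deg z>0$.
\end{lemma}
\begin{proof}
All the terms of $z$ have nonnegative coefficients, so it suffices to find a nondegenerate stratum of depth $n$ which dominates $Z$. Choose a closed point $x\in Z$ outside of $f(\nbar S)$ for every stratum $S\subset f^{-1}(Z)$ which does not dominate $Z$.

Every point of $\Gamma^n$ in the interior of $\Delta$ has the form $v(t(p))$ with $p\in\tube x$. Since $f$ is proper and surjective, $p$ lifts to $\calY(K^\circ)$. So $v(t(p))\in Q_y$ for some point $y$ over $x$. Only finitely many polytopes occur among the $Q_y$, so some $y$ over $x$ has $\dim Q_y=n$.

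Choose $n$ edges at a vertex of $P_y$ whose images under $\tau_y$ have linearly independent directions. As $P_y$ is a simple polytope, they span an $n$-dimensional face $F$, and $\tau_y$ is injective on $F$. Since $y\in\nbar{U_F}$, the point $y$ lies in the closure of a nondegenerate stratum $S$ of depth $n$. Then $S\subset f^{-1}(Z)$ and $x\in f(\nbar S)$, so $S$ dominates $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Persistence}]
By Lemmas \ref{lemma:Balanced} and \ref{lemma:Positive}, we can apply Theorem \ref{thm:Cycles} to $z$. It gives a nondegenerate stratum $S$ such that $Q_S$ is independent of type $\lambda$. Every point of $S$ is then independent of type $\lambda$.
\end{proof}

\subsection{Modifications with independent points}\label{subsec:Sufficient}

The independence hypothesis in Theorem \ref{thm:Persistence} is sharp, in the sense that all other points can be removed.

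\begin{prop}\label{prop:Modification}
Let $\calY$ be a polystable variety over $K^\circ$. There is a proper morphism $\calY'\to\calY$, which is an isomorphism on generic fibers, such that $\calY'$ is polystable and all of its points are independent.
\end{prop}
\begin{proof}
Let $N$ be the relative dimension. Only finitely many numbers $\beta_j$ occur in the standard polysimplices $P_y$. Let $P^\ast$ be the standard polysimplex which has, for each of these numbers, $N$ factors of dimension $N$ with that scale. Each $P_y$ is isomorphic to a face of $P^\ast$, and any two isomorphisms of $P_y$ onto faces of $P^\ast$ differ by an element of $\Aut(P^\ast)$. So the function given by Proposition \ref{prop:Subdivision} for $P^\ast$ induces a well-defined function $\psi$ on every $P_y$, compatibly with passage to faces. Its domains of linearity are independent standard polysimplices.

On a centered chart $U$ with polysimplex $P$, let $I_m$ be the ideal generated by the monomials $\mu$ with $\ell_\mu\geq m\psi$ on $P$. Let $y$ be a point of $U_F$. Suppose that $\ell_\mu\geq m\psi$ holds on $F$. Multiplying $\mu$ by a high power of the product of the $u_{ja}$ which are units at $y$ makes the inequality hold on all of $P$, as one checks at the vertices of the subdivision. Let $\calO$ be the henselian local ring at $y$. By Lemma \ref{lemma:Local}(\ref{part:Monomial}), the ideal $I_m\calO$ is therefore generated by all $g\in(\calO\otimes K)^\times$ with $\ell_g\geq m\psi$ on $P_y$. This description does not involve the chart, and $I_m$ is the unit ideal on the generic fiber. So the $I_m$ descend to ideals on $\calY$.

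Put $\calY'=\Proj\bigoplus_{m\geq0}I_m$. Over $\Spec R_P$, the same construction gives the toric scheme of the subdivision defined by $\psi$. Since $\Gamma$ is divisible, this scheme is of finite type; it is proper over $\Spec R_P$ and is covered by the schemes $\Spec R_Q$, where $Q$ runs over the domains of linearity. See \cite[Sections 6, 7 and 9]{Gubler}. Over $U$, the scheme $\calY'$ is the pullback of this toric scheme, so it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}(\ref{part:Sufficient})]
Every variety over $K^\circ$ has a polystable alteration, by \cite[Section 1.3.2 and Section 5]{ALPT}. Apply Proposition \ref{prop:Modification} to it. An independent point has at most $r$ factors.
\end{proof}

\subsection{Smooth projective varieties with unavoidable singularities}\label{subsec:Necessary}

To use Theorem \ref{thm:Persistence} we need a map of generic fibers to extend to the models. We arrange this by working inside an abelian scheme.

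Fix an elliptic curve $\calE$ over $K^\circ$, an integer $m\geq1$, and $\pi\in K$ with $0<v(\pi)<\infty$. Embed $\calE^{m+1}$ in a projective space over $K^\circ$ and choose a point $x$ of $\calE^{m+1}$. Choose linear forms $s_\infty,s_0,\ldots,s_m$ over $K^\circ$ such that $s_\infty(x)\neq0$ and $s_0/s_\infty,\ldots,s_m/s_\infty$ are local parameters at $x$ on the special fiber. For a form $s'$ of degree $m+1$ over $K^\circ$, put $s=s_\infty^{m+1}+\pi s'$ and consider the hypersurface
$$\mathcal H(m,\pi)=\{s_0s_1\cdots s_m=\pi s\}\subset\calE^{m+1}.$$
As $s'$ varies, the forms $s_0\cdots s_m-\pi s$ are Zariski dense in the space of all forms of degree $m+1$ over $K$. By Bertini's theorem, we can choose $s'$ so that the generic fiber is smooth. The generic fiber is connected, being an ample divisor in a variety of dimension at least two. The functions
$$t_0=s_0s_\infty^m/s,\qquad t_a=s_a/s_\infty\quad(1\leq a\leq m)$$
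are \'etale coordinates on $\calE^{m+1}$ near $x$, and in them the hypersurface is $t_0\cdots t_m=\pi$.

\begin{proof}[Proof of Theorem \ref{thm:Main}(\ref{part:Necessary})]
Since $k\leq r$, there are $\pi_1,\ldots,\pi_k\in K^\times$ whose valuations are positive and linearly independent over $\Q$. Put $e=d-\sum n_i$, and let $X$ be the generic fiber of
$$\mathcal H(n_1,\pi_1)\times\cdots\times\mathcal H(n_k,\pi_k)\times\calE^e\subset\calA:=\calE^{d+k}.$$
This is a smooth projective variety of dimension $d$. Let $\calX$ be its closure in $\calA$. The displayed product is polystable, hence flat, near an independent point of type $\lambda$. So it agrees with $\calX$ near that point.

Let $\calY$ be as in the theorem. Since $\calY_\eta$ is smooth, the rational map $\calY_\eta\dashrightarrow X\subset\calA_\eta$ is a morphism, by Weil's extension theorem. By Lemma \ref{lemma:Local}(\ref{part:Abelian}) it extends over an \'etale neighborhood of each point of $\calY$. These extensions are unique, so they descend to a morphism $\calY\to\calA$. As $\calY$ is integral, this factors through a dominant morphism $f\colon\calY\to\calX$. If $\calY$ is proper of relative dimension $d$ then $f$ is an alteration, and if $\calY$ is projective then $f$ is projective. In both cases Theorem \ref{thm:Persistence} gives a point of type $\lambda$.
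\end{proof}

Corollary \ref{cor:deJong} follows. If $r=1$, use part (\ref{part:Sufficient}). If $r\geq2$, use part (\ref{part:Necessary}) with $\lambda=(1,1)$ and $d=2$. Then $X$ is a product of two curves, and $\calX$ has no semistable alteration.

\subsection{Families over a base of higher dimension}\label{subsec:Families}

It remains to spread these examples out over affine space.

\begin{proof}[Proof of Theorem \ref{thm:Families}]
Let $\pi_1,\ldots,\pi_k$ be the coordinates on $\A^k_\kappa$. Give $\kappa(\pi_1,\ldots,\pi_k)$ a monomial valuation, trivial on $\kappa$, whose weights are positive and linearly independent over $\Q$. Extend it to an algebraic closure $K$. The residue field of $K$ is $\kappa$.

In the construction of Section \ref{subsec:Necessary} with $d=n$, we can take $\calE$, the projective embeddings and the linear forms to be defined over $\kappa$. Since $\kappa$ is infinite, we can also take the forms $s'$ to be defined over $\kappa$. The resulting $K$-variety, which we now call $X_K$, is then defined over $\kappa(\pi_1,\ldots,\pi_k)$. Taking its closure in $\calE^{n+k}\times\A^k_\kappa$ gives a projective family $X\to\A^k_\kappa$ with geometric generic fiber $X_K$.

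Let $X'\to B'$ be as in the theorem, and embed $\kappa(B')$ in $K$ over $\kappa(\pi_1,\ldots,\pi_k)$. Since $B'\to\A^k_\kappa$ is proper, the morphism $\Spec K^\circ\to\A^k_\kappa$ lifts to $B'$. The generic point of $\Spec K^\circ$ maps to that of $B'$, so local coordinates $b_j$ on $B'$ have nonzero images in $K^\circ$. Hence $X'\times_{B'}\Spec K^\circ$ is proper and polystable. Let $\calY$ be one of its connected components. Then $\calY$ is a proper polystable variety whose generic fiber is generically finite and dominant over $X_K$. By the proof of Theorem \ref{thm:Main}(\ref{part:Necessary}), it has a point of type $\lambda$. This proves the theorem, because $\calY_s$ is open in a closed fiber of $X'\to B'$ and has dimension $n=n_1+\cdots+n_k$.
\end{proof}

\end{document}
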